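\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathrm{E}}
\newcommand{\T}{\mathtt{T}}
\newcommand{\ii}{\mathrm{i}}
\allowdisplaybreaks

\begin{document}

\title{Mixtures of linear regressions:\\ polynomial time prediction with arbitrary predictors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Efficient algorithms for noisy mixtures of linear regressions have relied on predictors which are Gaussian, or otherwise well behaved. This paper shows that prediction needs no such condition. For any fixed number $k$ of components, the conditional density can be estimated in total variation, in polynomial time, under every distribution of the predictors. The weights and error variances are unknown, and no separation is assumed. The first step is a semidefinite program. Whenever the data lie within $\sigma$ of $k$ hyperplanes, it finds valid prediction sets made of at most $k$ intervals of total length at most $10k\sigma$, however the regimes are chosen.
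\end{abstract}

\section{Introduction}

Let $Y$ be an outcome and $X$ a vector of $p$ predictors, which may include a constant. In a mixture of $k$ linear regressions the density of $Y$ given $X=x$ is
\begin{equation}
f_x(y)=\sum_{l=1}^k w_l\,\phi_{\sigma_l}(y-x^\T\beta_l),\qquad w_l\ge 0,\quad \sum_{l=1}^k w_l=1,
\label{model}
\end{equation}
where $\phi_\sigma$ is the $N(0,\sigma^2)$ density. The target is $f$, and the loss is
\[
\|\widehat f-f\|=\int\!\!\int|\widehat f_x(y)-f_x(y)|\,\mathrm{d}y\,P_X(\mathrm{d}x),
\]
where $P_X$ is the unknown law of the predictors.

The model goes back to Quandt (1972) and De Veaux (1989). Fitting it is hard: with a general design, even finding two hyperplanes which pass exactly through the data is NP-hard (Yi, Caramanis and Sanghavi, 2014). Provably efficient methods have therefore restricted $P_X$, usually to be Gaussian. This excludes dummies, interactions, splines and thick tailed variables. The question I address is whether, for fixed $k$, the density $f$ can be learned in polynomial time with no restriction on $P_X$. To my knowledge this was open even for $k=2$.

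The answer is yes. Theorem \ref{thm:main} gives an estimator with $\E\|\widehat f-f\|\le\epsilon$ from
\[
n\le(2p/\epsilon)^{C_k}
\]
observations, where $C_k$ depends on $k$ alone. The bound involves no moment of $X$, condition number, signal to noise ratio, minimum weight or separation. The running time is polynomial in $n$ and in the logarithm of the scale of the problem, as is usual for the ellipsoid method.

The construction starts from a prediction set. Let $v(x,y)$ list the monomials in $(x,y)$ of total degree at most $k$. There are
\[
D=\binom{p+k+1}{k}\le(p+2)^k
\]
of them. For a real symmetric $D\times D$ matrix $M$ and $s>0$, define
\begin{align}
F_{M,s}(x,y)&=v(x,y+\ii s)^*M\,v(x,y+\ii s)-4\,v(x,y)^\T M\,v(x,y),\label{F}\\
U_{M,s}(x)&=\{y\in\mathbb{R}:F_{M,s}(x,y)>0\},\notag
\end{align}
where $\ii^2=-1$ and $^*$ is the conjugate transpose. The estimator $\widehat U$ solves
\begin{equation}
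M\succeq0,\qquad F_{M,s}(X_j,Y_j)>0,\quad j=1,\dots,n,
\label{sdp}
\end{equation}
for a small value of $s$. The problem is convex in $M$. It is feasible if the data lie within $s/2$ of $k$ hyperplanes, and \emph{every} solution gives short prediction sets at \emph{every} $x$. No rounding of $M$ is needed.

Section \ref{sect:lit} explains the ideas when $k=2$ and discusses earlier work. Section \ref{sect:est} defines $\widehat U$ and Section \ref{sect:prop} gives its properties. Section \ref{sect:density} treats the conditional density and Section \ref{sect:conc} concludes. The longer proofs are collected in the Appendix.

\section{The main ideas and the literature}\label{sect:lit}

Take $k=2$, write $r_l=y-x^\T\beta_l$, and suppose each observation has $|r_1|\le\sigma$ or $|r_2|\le\sigma$. I make seven points.

\subsection{Deriving $\widehat U$}

First, when $\sigma=0$ the data satisfy $r_1r_2=0$. This is a linear equation in the coefficients of a quadratic polynomial, and is the basis of the algebraic method of Vidal, Soatto, Ma and Sastry (2003). With noise, $r_1r_2$ is roughly an error multiplied by $x^\T(\beta_1-\beta_2)$. It inherits the tails of the predictors, and the weight which would remove them is unknown.

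Second, the polynomial can be compared with its own value at a nearby complex point:
\[
\frac{|(r_1+\ii s)(r_2+\ii s)|^2}{(r_1r_2)^2}=\Big(1+\frac{s^2}{r_1^2}\Big)\Big(1+\frac{s^2}{r_2^2}\Big).
\]
If one residual is at most $s/2$ in size, the ratio is at least $5$, whatever the other residual is. Clearing the denominator gives an inequality which is linear in the outer product of the coefficients. Formula (\ref{F}) uses $4$ in place of $5$ to leave some slack.

\subsection{From $\widehat U$ to $\widehat f$}

Third, under (\ref{model}) each $\E[Y^j|X=x]$ is a polynomial in $x$, as exploited by Chaganty and Liang (2013). These restrictions stay linear in the unknowns when they are combined using known functions of $x$. For a single regression, such functions can be chosen to neutralize thick tailed predictors (Krasker and Welsch, 1982; Shephard, 2020). Here I use them to form polynomials in $Y$ which are bounded near $\widehat U(x)$ and isolate one cluster of its intervals. Least squares then estimates local moments at a rate which does not depend on $P_X$.

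Fourth, local moments only resolve components whose $\sigma_l$ is not far below the largest. The others appear as spikes. Observations in the spikes nearly follow a mixture with fewer components, so the method can be applied to them recursively. Moitra and Valiant (2010) use a recursion over scales for Gaussian mixtures.

\subsection{Relation to other methods}

Fifth, Gaussian predictors have been studied intensively. Li and Liang (2018) and Chen, Li and Song (2020) recover separated coefficients. Diakonikolas and Kane (2020, 2024) estimate the density without separation, and the recent preprint arXiv:2612.50967 takes this line of work to polynomial time. These results have a much better dependence on $k$ than mine, but they use the law of $X$.

Sixth, results for other designs replace normality by other conditions. Chaganty and Liang (2013) need bounded predictors and well conditioned moment matrices, and their bounds are polynomial in these quantities. List decoding (Karmalkar, Klivans and Kothari, 2019) needs certifiable anti-concentration. Those papers recover coefficients, which need not be identified under a general $P_X$. The density $f$ is identified $P_X$-almost everywhere.

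Seventh, there is a literature on arbitrary switching. Minimizing the fitting error is NP-hard (Lauer, 2016). Ozay, Lagoa and Sznaier (2015) give moment relaxations of the algebraic method under bounded noise. The closest guarantees to those in Section \ref{sect:prop} are due to Berger et al.\ (2022), who relax the error tolerance and use the ellipsoid method, and Ghosh et al.\ (2022), who predict a list of $k$ values. Their global algorithms take time exponential in the dimension. Computing $\widehat U$ takes time polynomial in the dimension. The price is a factor of five in length, and intervals whose centers are not linear in $x$.

\section{Geometry and estimation of $U_{M,s}$}\label{sect:est}

The first result uses no data and no model.

\begin{theorem}[Length]\label{thm:length}
For every $M\succeq0$, $s>0$ and $x$, the set $U_{M,s}(x)$ is a union of at most $k$ open intervals, of total length at most $\pi ks/\log2<4.54\,ks$.
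\end{theorem}

\noindent\textbf{Proof.} See the Appendix.

\medskip
The second says that the convex problem has a solution.

\begin{theorem}[Feasibility]\label{thm:feas}
Define $b$ by $b^\T v(x,y)=\prod_{l=1}^k(y-x^\T\beta_l)$ and let $M_0=bb^\T$. If $\min_l|y-x^\T\beta_l|\le s/2$, then $F_{M_0,s}(x,y)\ge s^{2k}/5$.
\end{theorem}

\noindent\textbf{Proof.} With $r_l=y-x^\T\beta_l$, we have $F_{M_0,s}=\prod_l(r_l^2+s^2)-4\prod_lr_l^2$. The first product is at least $5\prod_lr_l^2$, so $F_{M_0,s}$ is at least a fifth of it. That product is also at least $s^{2k}$. QED.

\begin{example}
If $k=1$, then $U_{M_0,s}(x)$ is the interval with center $x^\T\beta_1$ and radius $s/\sqrt3$.
\end{example}

Now consider computation. Throughout, an \emph{operation} is an arithmetic step or comparison on real numbers, or finding the real roots of a univariate polynomial of degree at most $2k$.

Write $F_{M,s}(x,y)=\langle M,A_{x,y}\rangle$ in the Frobenius inner product, where
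\[
A_{x,y}=\mathrm{Re}\{v(x,y+\ii s)v(x,y+\ii s)^*\}-4\,v(x,y)v(x,y)^\T.
\]
Given $K\ge2$, put $D'=D(D+1)/2$ and
\[
R=(1+pK)^{2k}+1,\qquad \rho=\frac1{50D^2(2K)^{4k}},\qquad L=2D'(D'+1)\log(R/\rho).
\]
Thus $L=O(kD^4\log(pK))$. Run the central cut ellipsoid method on the symmetric matrices, starting from the ball of radius $R$ about zero. Let $M$ be the current center. There are two kinds of cut.
\begin{itemize}
\item If $M$ is not positive semidefinite, elimination finds $u$ with $u^\T Mu<0$. Keep the half where $u^\T(M'-M)u\ge0$.
\item If an observation has $F_{M,s}(x,y)\le0$, keep the half where $\langle M'-M,A_{x,y}\rangle\ge0$.
\end{itemize}

\begin{definition}\label{def:U}
Fix $\kappa\ge2$. Try $s=(2/\kappa)(1.1)^t$ for $t=0,1,\dots$. For each $s$, let $K$ be the largest of $\kappa$, $s$ and the absolute entries of the data. Make cuts until the center satisfies (\ref{sdp}), moving on to the next $s$ if more than $L$ cuts are made. Let $(\widehat M,\widehat s)$ be the first success and set $\widehat U=U_{\widehat M,\widehat s}$.
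\end{definition}

\section{Properties of the prediction sets}\label{sect:prop}

\subsection{Arbitrary sequences}

Start with data which arrive one at a time, with no stochastic structure.

\begin{assumption}\label{ass:A}
The sequence $(x_1,y_1),(x_2,y_2),\dots$ satisfies the following for known $s>0$, $K\ge2$ and unknown $\beta_1,\dots,\beta_k$.
\begin{enumerate}
\item[A1.] $\min_l|y_j-x_j^\T\beta_l|\le s/2$ for every $j$.
\item[A2.] The numbers $s$ and $1/s$, and all entries of $x_j$, $y_j$ and $\beta_l$, are at most $K$ in absolute value.
\end{enumerate}
\end{assumption}

At time $j$, make cuts of the first kind until $M\succeq0$ and announce $U_{M,s}(x_j)$. If it misses $y_j$, make a cut of the second kind. This use of the ellipsoid method to bound mistakes follows Maass and Tur\'an (1994).

\begin{theorem}\label{thm:online}
Under A1--A2, any sequence of cuts has length at most $L$. Hence the announced sets miss the outcome at most $L$ times in total.
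\end{theorem}

\noindent\textbf{Proof.} See the Appendix.

\begin{example}
Take a switching autoregression whose errors are bounded by $\sigma$, and let $s=2\sigma$. The regime and error may depend on the whole past. While A2 holds, forecasts of length at most $9.1k\sigma$ cover all but $O(kD^4\log(pK))$ outcomes.
\end{example}

\subsection{Random samples}

\begin{theorem}\label{thm:iid}
Let $K_n$ be the largest of $\kappa$ and the absolute entries of the data. On any data, $\widehat U$ is computed in a number of operations polynomial in $n$, $D$ and $\log K_n$.
\begin{enumerate}
\item[(a)] Suppose $\max_j\min_l|Y_j-X_j^\T\beta_l|\le\sigma$ for some $\sigma\ge1/\kappa$ and some $\beta_l$ with $\|\beta_l\|_\infty\le\kappa$. Then $\widehat s\le2.2\sigma$. For every $x$, the set $\widehat U(x)$ consists of at most $k$ intervals of total length at most $10k\sigma$.
\item[(b)] Suppose the pairs are i.i.d.\ from any law, $\epsilon,\delta\in(0,1)$, and
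\[
n\ge C_0\,\epsilon^{-1}\{D^2\log(2/\epsilon)+\log(2/\delta)\},
\]
where $C_0$ is an absolute constant. With probability at least $1-\delta$ over the sample, a new pair has $\Pr\{Y\notin\widehat U(X)\}\le\epsilon$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof.} By Theorem \ref{thm:online} with $\beta_l=0$, the search succeeds once $s\ge2\max_j|Y_j|$. So $O(\log K_n)$ values of $s$ are tried, which gives the running time. In (a) the search succeeds no later than the first $s\ge2\sigma$, and this $s$ is at most $2.2\sigma$. Theorem \ref{thm:length} bounds the length by $4.54\times2.2\,k\sigma<10k\sigma$.

For (b), every $F_{M,s}$ is a polynomial of degree at most $2k$ in $(x,y)$. These polynomials form a linear space of dimension at most $D^2$, so their positivity sets have VC dimension at most $D^2$. For such a class and the stated $n$, with probability at least $1-\delta$ every member containing the whole sample has probability at least $1-\epsilon$ (Blumer et al., 1989). QED.

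\begin{remark}
Someone who knew the $\beta_l$ would use $k$ intervals of length $2\sigma$ each. Part (a) is within a factor of five of their combined length, for all $k$ and $p$. As the choice of regime is unrestricted, the theorem covers threshold, max-affine and self-selection models.
\end{remark}

\section{Estimating the conditional density}\label{sect:density}

From here on $k$ is fixed, and $C$ denotes constants which depend only on $k$.

\begin{assumption}\label{ass:B}
The pairs $(X_j,Y_j)$ are i.i.d.\ and the following hold.
\begin{enumerate}
\item[B1.] The conditional density is (\ref{model}). The law $P_X$ is arbitrary.
\item[B2.] For a known $\kappa\ge2$, every $l$ has $\|\beta_l\|_\infty\le\kappa$ and $\sigma_l\ge1/\kappa$.
\end{enumerate}
\end{assumption}

B2 only tells the ellipsoid method how finely to search. The value of $\kappa$ has no effect on the sample size, and may be exponentially large in $p$ without losing polynomial time.

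The first stage estimates the conditional law in a weak metric. For finite measures on the line define
\[
d_s(\mu,\nu)=\sup\Big\{\Big|\int g\,\mathrm{d}(\mu-\nu)\Big|:\ |g|\le1,\ |g(y)-g(y')|\le|y-y'|/s\Big\}.
\]
Let $\mu_x$ be the law with density $f_x$, and $\sigma_{\max}=\max_l\sigma_l$.

\begin{theorem}\label{thm:coarse}
Assume B1--B2, let $0<\eta\le1/2$, and suppose every $w_l\ge\eta$. From $n\le(p/\eta)^C$ observations and $(n\log K_n)^C$ operations one can compute a scale $s$ and a rule $x\mapsto\widehat\mu_x$ such that
\[
\Pr\big\{s>C\sigma_{\max}\sqrt{\log(p/\eta)}\big\}\le\eta,\qquad \E\,d_s(\widehat\mu_X,\mu_X)\le\eta .
\]
The expectation is over the sample and a new $X$. Each $\widehat\mu_x$ is a finitely supported probability measure, listed in $n^C$ operations.
\end{theorem}

\noindent\textbf{Proof.} See the Appendix.

\medskip
The second stage smooths $\widehat\mu_x$ and applies the estimator for $k-1$ components to the observations which fall in its spikes. It does this for $k$ bandwidths and chooses among the results on fresh data. This gives the main result.

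\begin{theorem}\label{thm:main}
For each $k$ there are a constant $C_k$ and an algorithm with the following property. Given $p$, $\kappa$ and $\epsilon\in(0,1)$, it takes $n\le(2p/\epsilon)^{C_k}$ observations and performs at most $(2n\log K_n)^{C_k}$ operations. It returns a rule which maps each $x$, in $(2n)^{C_k}$ operations, to a piecewise constant probability density $\widehat f_x$. Under B1--B2,
\[
\E\|\widehat f-f\|\le\epsilon .
\]
\end{theorem}

\noindent\textbf{Proof.} See the Appendix.

\begin{remark}
The theorem controls all conditional probabilities at once:
\[
\E\sup_B\Big|\int_B\widehat f_X(y)\,\mathrm{d}y-\mu_X(B)\Big|\le\epsilon/2,
\]
where $B$ ranges over Borel sets. In particular, quantile forecasts taken from $\widehat f$ have the right conditional level up to an average error of $\epsilon/2$.
\end{remark}

\section{Conclusions}\label{sect:conc}

For a fixed number of regimes, conditions on the predictors are not needed for efficient prediction from a mixture of linear regressions. A convex problem locates the regimes at the scale of the noise. Polynomials adapted to those locations then turn the remaining task into least squares with bounded conditional variances.

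There are limits. The methods return predictions and not coefficients. The length bound for $\widehat U$ involves the largest residual, so it is sensitive to gross outliers in the outcome. The cost of $\widehat U$ has exponent $O(k)$, but the exponent $C_k$ for the density is far larger and I have not evaluated it. Theorem \ref{thm:main} therefore settles what is possible in polynomial time, and leaves the design of a practical density estimator open.

\section{Appendix}

\subsection{Proof of Theorem \ref{thm:length}}

Let $\gamma(z)=M^{1/2}v(x,z)$. This is a vector of real polynomials in $z$ of degree at most $k$, and
\[
F_{M,s}(x,y)=\|\gamma(y+\ii s)\|_2^2-4\|\gamma(y)\|_2^2 .
\]
If $\gamma\equiv0$ the set is empty. Otherwise $F_{M,s}(x,\cdot)$ has degree at most $2k$ and a negative leading coefficient. Its positivity set is a union of bounded open intervals whose endpoints are roots. An endpoint shared by two intervals is a multiple root. So there are at most $k$ intervals.

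The length bound is in the spirit of classical estimates for logarithmic derivatives (Macintyre and Fuchs, 1940). Let $G$ be a standard complex Gaussian vector in $\mathbb{C}^D$. For $u\ne0$, the difference $\E\log|G^\T u|-\log\|u\|_2$ is a finite constant. The polynomial $q(z)=G^\T\gamma(z)$ is almost surely nonzero and has at most $k$ roots $z_1,z_2,\dots$. Since $\gamma$ has real coefficients, $\|\gamma(y-\ii s)\|_2=\|\gamma(y+\ii s)\|_2$. Hence, for all but finitely many real $y$,
\begin{align*}
\log\frac{\|\gamma(y+\ii s)\|_2^2}{\|\gamma(y)\|_2^2}
&=\E\log\frac{|q(y+\ii s)\,q(y-\ii s)|}{|q(y)|^2}
=\E\sum_j\log\Big|1+\frac{s^2}{(y-z_j)^2}\Big|\\
&\le\E\sum_j\log\Big(1+\frac{s^2}{(y-\mathrm{Re}\,z_j)^2}\Big).
\end{align*}
The last expression is nonnegative. Its integral over $y$ is at most $2\pi ks$, because $\int\log(1+s^2/t^2)\,\mathrm{d}t=2\pi s$. It exceeds $\log4$ almost everywhere on $U_{M,s}(x)$. So the length is at most $2\pi ks/\log4$. QED.

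\subsection{Proof of Theorem \ref{thm:online}}

By A2, $\|b\|_2\le\|b\|_1\le(1+pK)^k$, and $\|A_{x,y}\|_F\le5D(2K)^{2k}$ at every observation. Let $\mathcal B$ be the Frobenius ball of radius $\rho$ about $M_0+\rho I$. Every $M'\in\mathcal B$ is positive semidefinite and has $\|M'-M_0\|_F\le2D\rho\le1$. So $\mathcal B$ lies in the starting ball. By Theorem \ref{thm:feas}, at every observation
\[
\langle M',A_{x,y}\rangle\ge\frac{s^{2k}}5-10D^2(2K)^{2k}\rho=\frac{s^{2k}-(2K)^{-2k}}5>0 .
\]
Thus neither kind of cut removes any point of $\mathcal B$. In dimension $D'$, a central cut multiplies the volume of the ellipsoid by at most $e^{-1/(2D'+2)}$ (Gr\"otschel, Lov\'asz and Schrijver, 1988, Ch.~3). After $t$ cuts, $\rho^{D'}\le R^{D'}e^{-t/(2D'+2)}$, so $t\le L$. QED.

\subsection{Proof of Theorem \ref{thm:coarse}}

Three lemmas are needed. The first follows the argument of Belkin and Sinha (2010). Let $\Theta$ be the compact set of $\theta=(\omega_l,u_l,t_l)_{l\le k}$ with
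\[
\omega_l\ge0,\qquad \sum_l\omega_l\le1,\qquad |u_l|\le1,\qquad 0\le t_l\le1,
\]
and put $\nu_\theta=\sum_l\omega_lN(u_l,t_l^2)$.

\begin{lemma}\label{lem:mom}
There are positive integers $J$ and $a$, depending only on $k$, such that for all $\theta,\theta'\in\Theta$,
\[
d_1(\nu_\theta,\nu_{\theta'})\le C\max_{0\le j\le J}\Big|\int u^j\,\mathrm{d}(\nu_\theta-\nu_{\theta'})\Big|^{1/a}.
\]
\end{lemma}

\noindent\textbf{Proof.} The $j$-th moment difference $\Delta_j$ is a polynomial in $(\theta,\theta')$. By Hilbert's basis theorem there is a $J$ such that $\Delta_0,\dots,\Delta_J$ generate the ideal of all the $\Delta_j$. On their common zero set $V\subset\Theta^2$ all moments agree. The measures have finite moment generating functions, so they agree on $V$.

The \L ojasiewicz inequality says that if $g,h$ are continuous semialgebraic functions on a compact semialgebraic set, and $h=0$ implies $g=0$, then $|g|^a\le C|h|$ for some $a$ and $C$ (Bochnak, Coste and Roy, 1998, Corollary 2.6.7). Take $g$ to be the distance to $V$ and $h=\max_{j\le J}|\Delta_j|$. Since $d_1(\nu_\theta,\nu_{\tilde\theta})\le\|\theta-\tilde\theta\|_1$, the triangle inequality gives $d_1(\nu_\theta,\nu_{\theta'})\le Cg(\theta,\theta')$. QED.

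\medskip
The second lemma supplies the localizing polynomials. Its bound is uniform in the distances between the centers, however unequal they are.

\begin{lemma}\label{lem:loc}
Let $r>0$ and $\Gamma\ge1$, let $m>J$ be an integer, and put $N=J+2^km^2$. Let $\mathcal C$ be a set of at most $k$ real numbers which are pairwise at least $\Gamma r$ apart. For each $c\in\mathcal C$ and $0\le j\le J$ there is an explicit polynomial $q_{c,j}$ of degree at most $N$ such that, for all $c'\in\mathcal C$ and $u\in\mathbb{R}$,
\[
\big|q_{c,j}(c'+ru)-u^j1_{c'=c}\big|\le C'\,\Gamma^{J-m}(1+|u|)^N .
\]
Here $C'$ depends only on $k$ and $m$.
\end{lemma}

\noindent\textbf{Proof.} Shift and scale so that $c=0$ and $r=1$. Order the other centers as $\Gamma\le|c_1|\le|c_2|\le\cdots$, and define
\[
\ell(y)=\prod_i(1-y/c_i)^{2^{i-1}},\qquad S(z)=1-(1-z^m)^m,\qquad q_{c,j}(y)=y^jS(\ell(y)).
\]
The degree of $\ell$ is less than $2^k$. Expanding the product gives
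\[
|\ell(u)-1|\le C'(1+|u|)^{2^k}/\Gamma .
\]
At $y=c_i+u$, the factor $|1-y/c_h|$ is at most $2|c_i|(1+|u|)$ for $h<i$, equals $|u|/|c_i|$ for $h=i$, and is at most $2+|u|$ for $h>i$. The net power of $|c_i|$ is $(2^{i-1}-1)-2^{i-1}=-1$. Therefore
\[
|\ell(c_i+u)|\le C'(1+|u|)^{2^k}/|c_i| .
\]
The polynomial $S$ has degree $m^2$. As $(1-z)^m$ divides $S(z)-1$, the first bound gives $|q_{c,j}(u)-u^j|\le C'\Gamma^{-m}(1+|u|)^N$. As $z^m$ divides $S(z)$, and $|c_i+u|\le|c_i|(1+|u|)$, the second gives $|q_{c,j}(c_i+u)|\le C'|c_i|^{j-m}(1+|u|)^N$. QED.

\medskip
The third lemma is a leverage argument of the kind used by Forster and Warmuth (2002).

\begin{lemma}\label{lem:ls}
Let $(Z_j,T_j)$, $j=0,\dots,n$, be i.i.d., with $Z_j\in\mathbb{R}^d$, $\E[T_j|Z_j]=Z_j^\T\vartheta$ and $\E[T_j^2|Z_j]\le B^2$. Let $\widehat t$ be the least squares prediction at $Z_0$ from observations $1,\dots,n$, clipped to $[-B,B]$. Then $\E(\widehat t-Z_0^\T\vartheta)^2\le5B^2d/(n+1)$.
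\end{lemma}

\noindent\textbf{Proof.} Condition on $Z_0,\dots,Z_n$. Put $W=\sum_{j=1}^nZ_jZ_j^\T$, and let $h=Z_0^\T(W+Z_0Z_0^\T)^+Z_0$ be the leverage of $Z_0$. Since $|Z_0^\T\vartheta|\le B$, clipping cannot increase the error, and the squared error is at most $4B^2$.

If $Z_0$ is outside the range of $W$, then $h=1$. Otherwise $h=\lambda/(1+\lambda)$ with $\lambda=Z_0^\T W^+Z_0$, and the unclipped prediction is unbiased with variance at most $B^2\lambda$. As $\min(\lambda,4)\le5\lambda/(1+\lambda)$, the conditional mean squared error is at most $5B^2h$ in both cases. The $n+1$ leverages are exchangeable and sum to at most $d$. QED.

\medskip
Now turn to the theorem. It suffices to obtain $C\eta$ in place of $\eta$ in the bound on $\E\,d_s$, as $\eta$ can then be rescaled. Set
\[
\Gamma=1/\eta,\qquad m=J+ka,\qquad \zeta=\Gamma^{J-m}=\eta^{ka}.
\]
Take $N$ from Lemma \ref{lem:loc}, and let $d=(N+1)(p+1)^N$ and $n_2=\lceil d/\zeta^2\rceil$.

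\paragraph{Step 1: locating the components.}
Compute $\widehat U$ and $s=\widehat s$ from $n_1$ observations, where $n_1$ is given by Theorem \ref{thm:iid}(b) with $\epsilon=\eta^2/(n_2+1)$ and $\delta=\eta$. Then $n_1\le(p/\eta)^C$. With probability at least $1-\eta$, all $n_1$ regression errors are at most $\sigma_{\max}\sqrt{2\log(2n_1/\eta)}$ in size. Theorem \ref{thm:iid}(a) gives the claim about $s$.

Call $x$ \emph{good} if $\mu_x(\widehat U(x)^c)\le\eta/2$. When the conclusion of Theorem \ref{thm:iid}(b) holds, Markov's inequality shows that a new $X$ fails to be good with probability at most $2\eta/(n_2+1)$.

At a good $x$, each Gaussian component gives probability at least $1/2$ to $\widehat U(x)$, because $w_l\ge\eta$. Its density is at most $1/(\sqrt{2\pi}\sigma_l)$, so Theorem \ref{thm:length} forces $\sigma_l\le4ks$. Also $\widehat U(x)$ must meet the interval $x^\T\beta_l\pm\sigma_l$, whose complement has probability below $1/2$. Hence $x^\T\beta_l$ is within $10ks$ of the midpoint of one of the intervals of $\widehat U(x)$.

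\paragraph{Step 2: clustering.}
For any $x$, start with these midpoints as centers and with $r=10ks$. While two centers are less than $\Gamma r$ apart, delete one of them by a fixed rule and replace $r$ by $2\Gamma r$. At the end, the centers $\mathcal C(x)$ are $\Gamma r$-separated and
\begin{equation}
1\le r/s\le C\eta^{1-k}.\label{rs}
\end{equation}
A point within $r$ of a center remains so after each update, since $r+\Gamma r\le2\Gamma r$.

So at a good $x$ each component $l$ can be assigned a center $c(l)$ with $|x^\T\beta_l-c(l)|\le r$, and $\sigma_l\le r$. The measures
\[
\nu_{x,c}=\sum_{l:c(l)=c}w_l\,N\Big(\frac{x^\T\beta_l-c}{r},\frac{\sigma_l^2}{r^2}\Big),\qquad c\in\mathcal C(x),
\]
are then of the form $\nu_\theta$. Mapping each by $u\mapsto c+ru$ and summing gives $\mu_x$. Integrating the bound of Lemma \ref{lem:loc} over each component shows that, at a good $x$,
\begin{equation}
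\Big|\E[q_{c,j}(Y)|X=x]-\int u^j\,\mathrm{d}\nu_{x,c}\Big|\le C\zeta,\qquad \E[q_{c,j}(Y)^2|X=x]\le B^2,
\label{local}
\end{equation}
where $B$ depends only on $k$.

\paragraph{Step 3: least squares.}
Fix $i\le k$ and $j\le J$. Let $T=q_{c,j}(Y)$, where $c$ is the $i$-th smallest point of $\mathcal C(X)$, and let $T=0$ if there is no such point. Then $T=\sum_{h=0}^Ne_h(X)Y^h$, where the functions $e_h$ are known after Step 1.

Under B1, $\E[Y^h|X=x]$ is a polynomial in $x$ of degree at most $h$. So $\E[T|X]$ is exactly linear in the vector $Z$ of all products of an $e_h(X)$ with a monomial in $X$ of degree at most $N$. This vector has at most $d$ entries. Regress $T$ on $Z$ using $n_2$ fresh observations, and clip the prediction to $[-B,B]$. Call the result $\widehat t_{i,j}(x)$.

Let $\mathcal E$ be the event that these $n_2$ predictors and the new $X$ are all good. By Step 1, $\Pr(\mathcal E^c)\le3\eta$. Given the first sample and $\mathcal E$, the $n_2+1$ pairs are i.i.d.\ and the conditional law of $Y$ is unchanged. Lemma \ref{lem:ls} and (\ref{local}) then give
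\begin{equation}
\E\Big[\sum_{i,j}\Big|\widehat t_{i,j}(X)-\int u^j\,\mathrm{d}\nu_{X,c_i}\Big|\ \Big|\ \mathcal E\Big]\le C\zeta,
\label{momerr}
\end{equation}
where $c_i$ runs over $\mathcal C(X)$.

\paragraph{Step 4: matching moments.}
For each center $c_i$, search the $O(\zeta^{-3k})$ points of $\Theta$ whose coordinates are multiples of $\zeta$. Choose $\widehat\theta_i$ to minimize $\max_{j\le J}|\int u^j\mathrm{d}\nu_\theta-\widehat t_{i,j}(x)|$. Moments are Lipschitz on $\Theta$, so (\ref{momerr}) still holds with the moments of $\nu_{\widehat\theta_i}$ in place of $\widehat t_{i,j}$. By Lemma \ref{lem:mom} and Jensen's inequality,
\[
\E\Big[\sum_i d_1(\nu_{\widehat\theta_i},\nu_{X,c_i})\ \Big|\ \mathcal E\Big]\le C\zeta^{1/a}=C\eta^k .
\]
In each $\nu_{\widehat\theta_i}$, replace the underlying standard normal variable by a standardized symmetric binomial with $\lceil\eta^{-2k}\rceil$ trials. By the Wasserstein form of the Berry--Esseen theorem, this adds at most $C\eta^k$.

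Map the measures back by $u\mapsto c_i+ru$ and sum them to obtain $\widetilde\mu_x$. The mapping turns an error in $d_1$ into an error in $d_s$ at most $r/s$ times as large. By (\ref{rs}), $\E[d_s(\widetilde\mu_X,\mu_X)|\mathcal E]\le C\eta$.

Finally, let $\widehat\mu_x$ be $\widetilde\mu_x$ scaled to have mass one, or a point mass if $\widetilde\mu_x=0$. The constant function $1$ is allowed in $d_s$, so this at most doubles the error. Off $\mathcal E$ the error is at most $2$. Thus $\E\,d_s(\widehat\mu_X,\mu_X)\le C\eta$. Every step is defined on arbitrary data and has the stated cost. QED.

\subsection{Proof of Theorem \ref{thm:main}}

Use induction on $k$. Each algorithm will return probability densities, within its time bound, on arbitrary data. It suffices to take $\epsilon\le1/2$ and prove a risk bound of $C\epsilon$.

Let $\mathcal A$ be the algorithm for $k-1$ components at accuracy $\epsilon$, and let $n_0$ be its sample size. Zero weights are allowed, so $\mathcal A$ also handles fewer components. When $k=1$, let $n_0=1$ and let $\mathcal A$ return a fixed uniform density; its accuracy will not be used. Put
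\[
\alpha=\epsilon/n_0,\qquad \tau=c_0\alpha^3/p,\qquad \eta=\tau^{2k+2},
\]
where $c_0\le1/(24k)$ is a small constant depending on $k$.

One fact is used twice. Let $f'$ be a mixture of at most $k-1$ components satisfying B2. Suppose $\mathcal A$ receives i.i.d.\ data whose law is within total variation distance $\alpha$ of $f'_x(y)\,\mathrm{d}y\,P_X(\mathrm{d}x)$. The laws of the two samples of size $n_0$ are within distance $n_0\alpha=\epsilon$, and the loss is at most $2$. So the output $\widehat f'$ satisfies
\begin{equation}
\E\|\widehat f'-f'\|\le3\epsilon.\label{stable}
\end{equation}

\paragraph{Step 1: the candidates.}
Candidate $0$ is the output of $\mathcal A$ on $n_0$ observations.

Next run the procedure of Theorem \ref{thm:coarse} on fresh data, giving $s$ and $\widehat\mu$. Let $\psi_h$ be the uniform density on $[-h,h]$. For each $j=1,\dots,k$, set $h=s\tau^{2j}$ and
\[
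\widehat g_x=\widehat\mu_x*\psi_h,\qquad H(x)=\Big\{y:\int_{y-2h}^{y+2h}\widehat g_x(t)\,\mathrm{d}t\ge\alpha/2\Big\}.
\]
Then $\widehat g_x$ is a step function and $H(x)$ is a finite union of intervals, both of polynomial size. Draw $n'=\lceil4n_0/(\alpha\epsilon^2)\rceil$ fresh observations and retain those with $Y\in H(X)$. Let $\widehat w$ be the fraction retained. Let $\widehat f'$ be the output of $\mathcal A$ on the first $n_0$ retained observations, or a fixed uniform density if there are too few. Candidate $j$ is
\begin{equation}
\widehat g_x1_{H(x)^c}+\widehat w\,\widehat f'_x,\label{cand}
\end{equation}
scaled to integrate to one at each $x$, with a fixed uniform density used if it vanishes. The scaling at most doubles the loss.

Suppose some weight is below $\alpha$, which requires $k\ge2$. Deleting that component and rescaling gives $f'$ with $\|f-f'\|\le2\alpha$. By (\ref{stable}), candidate $0$ has risk at most $5\epsilon$. In Steps 2--4 assume instead that every $w_l\ge\alpha$. As $\alpha\ge\eta$, Theorem \ref{thm:coarse} applies.

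\paragraph{Step 2: one bandwidth separates the scales.}
Since $p\le1/\tau$ and $\tau\le c_0$, a small enough $c_0$ ensures that $C\sqrt{\log(p/\eta)}\le1/\tau$. By Theorem \ref{thm:coarse} and Markov's inequality, with probability at least $1-2\tau$,
\begin{equation}
s\tau\le\sigma_{\max},\qquad \int d_s(\widehat\mu_x,\mu_x)\,P_X(\mathrm{d}x)\le\tau^{2k+1}.
\label{event}
\end{equation}
Condition on $(s,\widehat\mu)$ satisfying (\ref{event}).

The $k$ open intervals $(s\tau^{2j+1},s\tau^{2j-1})$ are disjoint and none contains $\sigma_{\max}$. So one of them contains no $\sigma_l$. Fix this $j$ and its bandwidth $h$. Each component is either \emph{wide}, with $\sigma_l\ge h/\tau$, or \emph{narrow}, with $\sigma_l\le\tau h$. At least one is wide. Split the sum (\ref{model}) accordingly as $f=f^W+f^N$, and define
\[
g_x=f^W_x+\sum_{l\ \mathrm{narrow}}w_l\,\psi_h(\cdot-x^\T\beta_l),\qquad e(x)=\int|\widehat g_x-g_x|\,\mathrm{d}y .
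\]

If $|\varphi|\le1$, then $\varphi*\psi_h$ is bounded by one and is $(1/h)$-Lipschitz. Hence
\[
\int|(\widehat\mu_x-\mu_x)*\psi_h|\,\mathrm{d}y\le(s/h)\,d_s(\widehat\mu_x,\mu_x).
\]
A shift by $t$ moves $\phi_\sigma$ by at most $|t|/\sigma$ in $L^1$, and moves $\psi_h$ by at most $|t|/h$. So $\phi_{\sigma_l}*\psi_h$ is within $\tau$ of $\phi_{\sigma_l}$ for wide $l$, and within $\tau$ of $\psi_h$ for narrow $l$. With (\ref{event}) this gives
\[
\E\,e(X)\le2\tau,\qquad \Pr\{e(X)>\alpha/4\}\le8\tau/\alpha .
\]

\paragraph{Step 3: $H$ isolates the narrow components.}
Take $x$ with $e(x)\le\alpha/4$, and note that $f^W_x\le\tau/h$.

If $y$ is within $h$ of a narrow mean, then $[y-2h,y+2h]$ has $g_x$-mass at least $\alpha$, so $y\in H(x)$. If $y$ is more than $3h$ from every narrow mean, this interval has $g_x$-mass at most $4\tau<\alpha/4$, so $y\notin H(x)$.

It follows that $H(x)$ has length at most $6kh$, and that $g_x=f^W_x$ off $H(x)$. Moreover,
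\[
\int_{H(x)}f^W_x\,\mathrm{d}y\le6k\tau,\qquad \int_{H(x)^c}f^N_x\,\mathrm{d}y\le\Pr\{|N(0,1)|>1/\tau\}\le\tau .
\]
At the remaining $x$, each of the two errors below is at most $2$. Therefore
\begin{equation}
\max\big\{\|\widehat g1_{H^c}-f^W\|,\ \|f1_H-f^N\|\big\}\le2\tau+6k\tau+16\tau/\alpha\le\alpha^2 .
\label{split}
\end{equation}

\paragraph{Step 4: the recursive call.}
Let $w$ be the total narrow weight and $w_H=\Pr\{Y\in H(X)\}$. By (\ref{split}), $|w_H-w|\le\alpha^2$. So $\E|\widehat w-w|\le\alpha^2+\epsilon$. If there is no narrow component, this and (\ref{split}) already show that (\ref{cand}) has risk at most $C\epsilon$.

Otherwise $w\ge\alpha$ and $w_H\ge\alpha/2$. The number of retained observations is binomial with mean at least $2n_0/\epsilon^2$. By Chebyshev's inequality it is below $n_0$ with probability at most $2\epsilon^2$.

Given that enough are retained, the first $n_0$ are i.i.d.\ with density $f1_H/w_H$ relative to $\mathrm{d}y\,P_X(\mathrm{d}x)$. By (\ref{split}),
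\[
\|f1_H/w_H-f^N/w\|\le2\alpha^2/w\le2\alpha .
\]
Now $f^N/w$ is a mixture of at most $k-1$ components, so (\ref{stable}) gives $\E\|\widehat f'-f^N/w\|\le3\epsilon+4\epsilon^2$. The loss of (\ref{cand}) is at most
\[
\|\widehat g1_{H^c}-f^W\|+|\widehat w-w|+w\,\|\widehat f'-f^N/w\|,
\]
whose expectation is at most $C\epsilon$. Failure of (\ref{event}) adds at most $4\tau$. In every case, then, the candidates $f^0,\dots,f^k$ satisfy
\[
\E\min_j\|f^j-f\|\le C\epsilon .
\]

\paragraph{Step 5: choosing a candidate.}
This is the minimum distance rule (Devroye and Lugosi, 2001, Ch.~6), applied to conditional densities. Let $\mathcal S$ consist of the sets $\{(x,y):f^i_x(y)>f^j_x(y)\}$. For $S\in\mathcal S$, write $S_x$ for its section at $x$. With $n''=\lceil\epsilon^{-2}\rceil$ fresh observations, let $\widehat f$ be the candidate which minimizes
\[
\widehat\Delta_j=\max_{S\in\mathcal S}\Big|\frac1{n''}\sum_{t=1}^{n''}\Big\{1_S(X_t,Y_t)-\int_{S_{X_t}}f^j_{X_t}(y)\,\mathrm{d}y\Big\}\Big| .
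\]
The integrals are exact finite sums, since the candidates are step functions.

Let $\Delta_j$ be the same maximum with expectations in place of averages, and let $\xi=\max_j|\widehat\Delta_j-\Delta_j|$. There are at most $(k+1)^3$ averages of variables bounded by one, so $\E\xi\le C\epsilon$. We have $\Delta_j\le\|f^j-f\|/2$, while Scheff\'e's identity gives $\|f^i-f^j\|\le2(\Delta_i+\Delta_j)$. The chosen index $i$ has $\Delta_i\le\Delta_j+2\xi$ for every $j$. Hence
\[
\|\widehat f-f\|\le3\min_j\|f^j-f\|+4\xi,
\]
and $\E\|\widehat f-f\|\le C\epsilon$.

By induction $n_0$ is polynomial in $p/\epsilon$, and hence so are $1/\eta$, $n'$ and $n''$. The algorithm makes at most $k+1$ calls to $\mathcal A$ and one call to the procedure of Theorem \ref{thm:coarse}. The rest is arithmetic on step functions of polynomial size. This gives the sample and time bounds. QED.

\end{document}
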